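\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\exc}{\mathrm{ex}}
\newcommand{\qed}{\hfill$\Box$}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Chaos in temperature in diluted spin glass models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove chaos in temperature in the Viana-Bray model without external field, for every connectivity, every symmetric distribution of couplings with finite variance, and every pair of distinct positive temperatures. The result holds at the level of the free energy: it is exponentially unlikely that configurations sampled at the two temperatures have an overlap bounded away from zero. The same is true in the diluted $K$-spin model with Gaussian couplings for all $K\geq 2$. The Hamiltonian is not perturbed. Instead, we apply the cavity method to a family of effective clauses that the random graph already contains, and whose strengths depend on the temperature in different ways.
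\end{abstract}

\section{Introduction}

Chaos in temperature is the prediction that an arbitrarily small change of temperature completely reorganizes the Gibbs measure of a large spin glass. It goes back to McKay, Berker and Kirkpatrick \cite{MBK}, Fisher and Huse \cite{FH}, and Bray and Moore \cite{BM}. In a mean field model without external field, it means that two configurations sampled with the same disorder at different temperatures are nearly orthogonal. The strong form of the prediction is that any other overlap costs a free energy proportional to the size of the system. This cost was computed by the replica method near the critical temperature, by Rizzo and Crisanti \cite{RC} in the Sherrington-Kirkpatrick model and by Parisi and Rizzo \cite{PR} in diluted models, of which the Viana-Bray model \cite{VB} is the basic example. Talagrand \cite{Tal} proposed the strong form as a mathematical problem.

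The rigorous results known to us concern fully connected models. After the work of Chen and Panchenko \cite{CP1} and Chen \cite{Chen}, Panchenko \cite{PChaos} proved chaos in temperature in generic even $p$-spin models. Aronow and Lopatto \cite{AL} recently proved it in the Sherrington-Kirkpatrick model without external field. It holds in some spherical models \cite{BSZ} and fails in others \cite{Subag}, so it is not a formal consequence of replica symmetry breaking. In diluted models, chaos in \emph{disorder} was established by Chen and Panchenko \cite{CP2} and by Chen, Kim and Sen \cite{CKS}, and the M\'ezard-Parisi formula for the free energy of one system is now a theorem \cite{OAI,PMP}. We are not aware of any earlier proof of chaos in temperature in the spin glass phase at finite connectivity, even without a rate. In this paper we prove the strong form at all connectivities and temperatures.

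Our starting point is an idea of Panchenko \cite{PRSB}. To describe finite-RSB asymptotic Gibbs measures, he added to the Hamiltonian a rich family of clauses of small but extensive total size. Any finite arrangement of these clauses occurs with positive probability, so the cavity equations hold for each arrangement separately, and one can extract identities from them by expanding in the strengths of the clauses. We cannot change the model in this way, because a strict inequality between free energies need not survive when the new clauses are removed. However, a suitable family is already present. A sparse random graph contains a positive density of copies of any finite tree, and summing over the inner spins of a copy turns it into one effective clause. We apply the scheme of \cite{PRSB} to these clauses.

Three other ideas should be credited. That decimation acts differently on the couplings at different temperatures is the heuristic of \cite{MBK}. That two systems decouple when different parts of their Hamiltonians have different ratios of temperatures was used in \cite{CP1}. Finally, the parity constraint that gauge symmetry puts on a Fourier expansion in the disorder was used to prove chaos in disorder by Chatterjee \cite{Chat} and in \cite{CKS}. In the last section we combine this constraint with the sparsity of small subgraphs.

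\section{Main results}

It will be convenient to allow clauses of several sizes in one Hamiltonian.

\medskip
\noindent
\textbf{The model.} Fix $K\geq 2$. For $2\leq k\leq K$, let $\Lambda_k$ be a finite symmetric measure on $\Reals\setminus\{0\}$, possibly zero, with $\int J^2\,d\Lambda_k<\infty$. A clause $e$ of size $k$ consists of a tuple of sites $(i_1,\ldots,i_k)\in\{1,\ldots,N\}^k$ and a coupling $J_e$. For each $k$, we take a Poisson number of clauses of size $k$ with mean $N\Lambda_k(\Reals)$. Their sites are uniform, their couplings have distribution proportional to $\Lambda_k$, and all these choices are independent. The resulting collection $\omega$ is a Poisson process with intensity $N^{1-k}\Lambda_k(dJ)$ on each tuple of length $k$. Repeated clauses are treated as different elements of $\omega$.

For $\sigma\in\Sigma_N=\{-1,+1\}^N$ and a tuple of sites $I=(i_1,\ldots,i_p)$, we write $\sigma_I=\sigma_{i_1}\cdots\sigma_{i_p}$, and $\sigma_e$ denotes this product over the sites of $e$. The Hamiltonian and the Gibbs measure are
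\begin{equation}
H_N(\sigma)=\sum_{e\in\omega}J_e\sigma_e,
\qquad
G_\beta(\sigma)=\frac{\exp\beta H_N(\sigma)}{Z_N(\beta)}.
\end{equation}
We assume that at least one of the following conditions holds:
\begin{enumerate}
\item[(A)] $\Lambda_2\neq 0$;
\item[(B)] for some $k$, the support of $\Lambda_k$ contains a nonempty open interval.
\end{enumerate}

\noindent
\textbf{Example 1.} (Viana-Bray model) Let $K=2$ and let $\Lambda_2$ be $\lambda$ times the distribution of a symmetric coupling with finite variance, for instance Rademacher or Gaussian. Condition (A) holds for every connectivity $\lambda>0$.

\medskip
\noindent
\textbf{Example 2.} (Diluted $K$-spin model) Let $\Lambda_K$ be $\lambda$ times the standard Gaussian distribution and let $\Lambda_k=0$ for $k<K$. Condition (B) holds for every $\lambda>0$ and every $K\geq 2$, even or odd.

\medskip
\noindent
\textbf{Chaos in temperature.} Let $R(\sigma,\tau)=N^{-1}\sum_{i\leq N}\sigma_i\tau_i$ be the overlap. In the following theorem, both Gibbs measures are defined with the same $\omega$.

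\begin{theorem}\label{ThMain}
Assume (A) or (B). For any $0<\beta_1<\beta_2<\infty$ and $\eps\in(0,1]$,
\begin{equation}
\limsup_{N\to\infty}\frac1N\,\e\log\,(G_{\beta_1}\otimes G_{\beta_2})\bigl(|R(\sigma,\tau)|\geq\eps\bigr)<0.
\label{main1}
\end{equation}
If, in addition, $\sum_k\int e^{t|J|}\,d\Lambda_k<\infty$ for some $t>0$, then there is a constant $C$, independent of $N$, such that
\begin{equation}
\e\,(G_{\beta_1}\otimes G_{\beta_2})\bigl(|R(\sigma,\tau)|\geq\eps\bigr)\leq Ce^{-N/C}.
\label{main2}
\end{equation}
\end{theorem}
The quantity in (\ref{main1}) is the free energy of the two systems with constrained overlap minus the sum of their free energies. The theorem therefore establishes the positivity of the cost studied in \cite{PR}, at all temperatures. It makes no assumption on the type of replica symmetry breaking, and the proof uses no formula for the free energy.

The argument is by contradiction and gives no explicit value of $C$. It does not cover external fields, random regular graphs, or the pure $K$-spin model with $K\geq3$ and Rademacher couplings. The last model is covered once any positive density of clauses of size two is added to it.

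\section{General idea of the proof}\label{SecIdea}

Fix $\beta_1<\beta_2$. We will call $\sigma$ the hot system and $\tau$ the cold system. For $u\in[-1,1]$ and $\kappa\geq0$, let
$$
\varphi_N(u,\kappa)=\frac1N\,\e\log\sum_{\sigma,\tau}G_{\beta_1}(\sigma)G_{\beta_2}(\tau)\,e^{-\kappa N|R(\sigma,\tau)-u|}\leq 0.
$$
We will prove the main result in the following form.

\begin{theorem}\label{ThSoft}
If $\limsup_{N\to\infty}\varphi_N(u,1)=0$ then $u=0$.
\end{theorem}
\textbf{Proof of Theorem \ref{ThMain}.} Let $g\geq0$ be a nonrandom function on $\Sigma_N^2$ that is not identically zero, and let $X=\log(G_{\beta_1}\otimes G_{\beta_2})(g)$. Adding a clause $e$ changes $X$ by at most $2(\beta_1+\beta_2)|J_e|$. Let us condition on the number $m$ of clauses and reveal them one at a time. The martingale differences of $X$ are bounded by $C(1+|J_e|)$, and $\e(X|m)$ is $C$-Lipschitz in $m$. Hence $\mathrm{Var}(X)\leq CN$. If the couplings have an exponential moment, Bernstein's inequality for martingales and the tail bound for $m$ also give, for every $x>0$,
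\begin{equation}
\p(X\geq \e X+xN)\leq C_xe^{-N/C_x}.
\label{conc}
\end{equation}

By Theorem \ref{ThSoft}, $c_u=-\limsup_N\varphi_N(u,1)>0$ for $u\neq0$. Cover $\{\eps\leq|u|\leq1\}$ by finitely many intervals $(u-c_u/2,u+c_u/2)$ with $u\neq 0$. The indicator that $R$ belongs to such an interval is at most $e^{Nc_u/2}e^{-N|R-u|}$. By the variance bound, the expected maximum of the corresponding logarithms exceeds the maximum of their expectations by $O(\sqrt N)$. This proves (\ref{main1}). Applying (\ref{conc}) to the indicator of $\{|R|\geq\eps\}$ then gives (\ref{main2}).
\qed

\medskip
\noindent
\textbf{The coupled system.} From now on we fix $u$ and a subsequence along which $\varphi_N(u,1)\to0$. All limits in $N$ are taken along this subsequence. Let $\kappa_N=|\varphi_N(u,1)|^{1/2}$, which is positive and tends to zero, and let
\begin{equation}
F=F(\omega)=\log\sum_{\sigma,\tau}\exp\Bigl(\beta_1H_N(\sigma)+\beta_2H_N(\tau)-\kappa_NN|R(\sigma,\tau)-u|\Bigr).
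\label{defF}
\end{equation}
We denote the corresponding Gibbs measure on $\Sigma_N^2$ by $\nu$, its replicas by $(\sigma^\ell,\tau^\ell)_{\ell\geq1}$, and the average over them by $\la\,\cdot\,\ra$. Since $|R-u|\leq2$,
\begin{equation}
\nu(\sigma,\tau)\leq e^{2\kappa_NN}G_{\beta_1}(\sigma)G_{\beta_2}(\tau).
\label{density}
\end{equation}
The function $\kappa\mapsto\varphi_N(u,\kappa)$ is convex and nonincreasing, and it vanishes at zero. Therefore, once $\kappa_N\leq 1$,
\begin{equation}
\e\bigl\la|R(\sigma^1,\tau^1)-u|\bigr\ra=-\partial_\kappa\varphi_N(u,\kappa_N)\leq\frac{|\varphi_N(u,1)|}{\kappa_N}=\kappa_N\to0.
\label{self}
\end{equation}
Our first goal is to show that, up to sign, the overlap is the same when $\sigma$ and $\tau$ come from different replicas.

\begin{theorem}\label{ThRigid}
We have $\lim_{N\to\infty}\e\bigl\la\bigl(R(\sigma^1,\tau^2)^2-u^2\bigr)^2\bigr\ra=0$.
\end{theorem}

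Let us explain why this should hold in the Viana-Bray model with Rademacher couplings. A path of $L$ edges whose inner vertices have degree two acts on its endpoints as a single clause. Its strength is $a=\tanh^L\beta_1$ in the hot system and $b=\tanh^L\beta_2$ in the cold system, so $a\ll b\ll1$ for large $L$. The hot spins can correlate with the signs of such paths only to order $a$. There are order $N$ paths, so this remains true after a change of density as in (\ref{density}). On the other hand, under $\nu$ the hot system also feels the paths through the cold system, and a cavity computation gives a correlation of approximately
$$
b\,\e\bigl\la R(\sigma^1,\tau^1)^2-R(\sigma^1,\tau^2)^2\bigr\ra.
$$
The coefficient of $b$ must therefore vanish. Other trees give the fourth moment. We carry this out in Sections \ref{SecCavity} and \ref{SecOverlap}.

Theorem \ref{ThRigid} still leaves the possibility that both systems are aligned, up to sign, with one direction determined by the disorder. We rule this out in Section \ref{SecFourier}. Such an alignment would survive the resampling of any bounded number of signs of the couplings. In the Fourier expansion of $F$ in these signs, it would then put substantial weight on small subgraphs with no leaves and many vertices of degree four. A sparse random graph has no such subgraphs.

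\section{Key properties of the random hypergraph}\label{SecGraph}

We write $J_e=s_e|J_e|$. Given the sites and the absolute values of the couplings, the signs $s_e$ are independent and uniform.

\medskip
\noindent
\textbf{Gadgets.} A \emph{gadget} $T$ is a finite collection of tuples $e$ of distinct vertices, of sizes $k_e\in\{2,\ldots,K\}$, such that the incidence graph between the tuples and their vertices is a forest. Each tuple carries a number $j_e>0$ from the support of $\Lambda_{k_e}$. A vertex is a \emph{terminal} if it belongs to exactly one tuple, and it is \emph{internal} otherwise. If $T$ has $p$ terminals, $v$ internal vertices and $n(T)$ connected components, then
\begin{equation}
p+v-\sum_{e\in T}(k_e-1)=n(T).
\label{euler}
\end{equation}

Fix a tolerance $\eta\in(0,1)$. A \emph{copy} of $T$ in $\omega$ is an injective map from the vertices of $T$ to the sites, together with a choice of a clause of $\omega$ on the image of each tuple $e$, such that $\bigl||J_e|-j_e\bigr|\leq\eta$ and no other clause of $\omega$ contains the image of an internal vertex. For a copy $\CC$, we denote by $I(\CC)$ the tuple of its terminals and by $s_\CC$ the product of the signs of all its clauses. The set of copies does not depend on the signs.

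A site is \emph{isolated} if it belongs to no clause. Given $\omega$, we construct a \emph{planted copy} $\CC$ of $T$ as follows. We map the internal vertices to distinct isolated sites, chosen uniformly, and the terminals to distinct sites chosen uniformly among all the remaining ones. On each tuple we put a new clause, whose coupling is drawn independently from the normalized restriction of $\Lambda_{k_e}$ to $\{||J|-j_e|\leq\eta\}$. The enlarged collection is denoted by $\omega+\CC$.

By a second moment computation, the fraction of isolated sites converges in probability to $\pi_0=\exp(-\sum_kk\Lambda_k(\Reals))>0$. The construction is therefore possible with probability $1-o(1)$, and we ignore the complementary event. Conditionally on $\omega$, the terminals are within $O(1/N)$ in total variation of independent uniform sites, and the new signs are uniform and independent of everything else.

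\begin{lemma}\label{LemPlant}
There is a constant $\gamma_T=\gamma_T(\eta)>0$ such that, for any functions $\Phi=\Phi_N$ bounded uniformly in $N$,
$$
\frac{1}{\gamma_TN^{n(T)}}\,\e\sum_{\text{\rm copies }\CC\text{ \rm of }T}\Phi(\omega,\CC)=\e\,\Phi(\omega+\CC,\CC)+o(1),
$$
where $\CC$ on the right hand side is a planted copy.
\end{lemma}
\textbf{Proof.} We use the multivariate Mecke formula (Theorem 4.4 in \cite{LP}). It states that the expected sum of $f(\omega,e_1,\ldots,e_m)$ over tuples of distinct points of a Poisson process equals the integral of $\e f(\omega+e_1+\cdots+e_m,e_1,\ldots,e_m)$ against the $m$th power of the intensity. Clauses added in the shape of $T$ form a copy exactly when the internal sites are isolated in $\omega$. If $n_0$ is the number of isolated sites, the expected sum in the lemma is therefore
$$
\prod_{e\in T}N^{1-k_e}\Lambda_{k_e}\bigl(||J|-j_e|\leq\eta\bigr)\cdot\e\bigl[(n_0)_v(N-v)_p\,\Phi(\omega+\CC,\CC)\bigr],
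$$
where $(x)_m$ is the falling factorial. By (\ref{euler}) and bounded convergence, the claim holds with $\gamma_T=\pi_0^v\prod_e\Lambda_{k_e}(||J|-j_e|\leq\eta)$.
\qed

\medskip
\noindent
\textbf{Sparsity.} For a set of clauses $S\subseteq\omega$, let $V(S)$ be the set of sites that appear in $S$, and define the excess
$$
\exc(S)=\sum_{e\in S}(k_e-1)-|V(S)|.
$$
The following is a standard first moment estimate.

\begin{lemma}\label{LemSparse}
For every $\theta>0$ there is $\delta>0$ such that, with probability $1-o(1)$, every $S\subseteq\omega$ with $|S|\leq\delta N$ satisfies $\exc(S)\leq\theta|S|$.
\end{lemma}
\textbf{Proof.} Consider sets of $m$ clauses with total size $D=\sum k_e$, with $v\leq Km$ sites, and with excess $x=D-m-v>\theta m$. Their expected number is at most
$$
\binom Nv\frac{C^m}{m!}\,v^DN^{m-D}\leq e^vC^m\,\frac{v^m}{m!}\Bigl(\frac vN\Bigr)^x\leq C_1^m\Bigl(\frac{Km}{N}\Bigr)^{\theta m}
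$$
when $Km\leq N$. Summing over the at most $(Km)^2$ pairs $(D,v)$ only changes $C_1$ to some $C_2$. Choose $\delta\leq1/K$ with $C_2(K\delta)^\theta\leq1/2$. For $1\leq m\leq\delta N$ the bound is at most $2^{-m}$, and for each fixed $m$ it tends to zero. Hence the sum over $m$ tends to zero.
\qed

\section{Cavity equations for the gadgets}\label{SecCavity}

Let $T$ be a gadget with signs $(s_e)_{e\in T}$, and attach its terminals to a tuple of sites $I$. For $\ell=1,2$, its effective weight at inverse temperature $\beta_\ell$ is
\begin{equation}
W_\ell(\sigma)=\Av\prod_{e\in T}\bigl(1+s_e\tanh(\beta_\ell j_e)\,\sigma_e\bigr)>0.
\label{defW}
\end{equation}
Here the terminals carry the spins $(\sigma_i)_{i\in I}$, and $\Av$ is the uniform average over new spins placed at the internal vertices. Let $s_T=\prod_{e\in T}s_e$, and let $\e_{s,I}$ denote the average over independent uniform signs and independent uniform sites in $I$. For the measure $\nu$, and for an arbitrary probability measure $\mu$ on $\Sigma_N$, define
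\begin{equation}
A_T(\nu)=\e_{s,I}\,s_T\frac{\la\sigma_IW_1(\sigma)W_2(\tau)\ra}{\la W_1(\sigma)W_2(\tau)\ra},
\qquad
B_T(\mu)=\e_{s,I}\,s_T\frac{\mu(\sigma_IW_1(\sigma))}{\mu(W_1(\sigma))}.
\label{defAB}
\end{equation}
The quantity $B_T$ does not involve $\beta_2$. The main result of this section says that the quantities $A_T$ nevertheless inherit every linear inequality that the quantities $B_T$ satisfy.

\begin{theorem}\label{ThCavity}
Let $\mathcal T$ be a finite set of gadgets and let $(w_T)_{T\in\mathcal T}$ and $c$ be real numbers. Suppose that $\sum_Tw_TB_T(\mu)\leq c$ for all $N$ and all probability measures $\mu$ on $\Sigma_N$. Then
$$
\limsup_{N\to\infty}\sum_{T\in\mathcal T}w_T\,\e A_T(\nu)\leq c.
$$
\end{theorem}
We first compute the effect of planting one copy.

\begin{lemma}\label{LemCavity}
Let $\CC$ be a planted copy of $T$ with terminals $I$, and let $\nu^+$ be the coupled Gibbs measure for $\omega+\CC$. Then
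\begin{align}
\nu^+(\sigma_I)&=\frac{\la\sigma_IW_1(\sigma)W_2(\tau)\ra}{\la W_1(\sigma)W_2(\tau)\ra}+O(\eta+\kappa_N),
\label{cav1}\\
F(\omega+\CC)&=F(\omega)+c_T+\log\la W_1(\sigma)W_2(\tau)\ra+O(\eta+\kappa_N),
\label{cav2}
\end{align}
where $c_T$ and the implied constants depend only on $T,\beta_1,\beta_2$.
\end{lemma}
\textbf{Proof.} Replacing each $|J_e|$ in $\CC$ by $j_e$ changes all Boltzmann weights by factors $e^{O(\eta)}$. The $v$ internal sites are isolated in $\omega$, so their spins enter (\ref{defF}) only through the last term, which they can change by at most $2v\kappa_N$. Thus, under $\nu$ and given all other spins, they are uniform up to a factor $e^{O(\kappa_N)}$. We now write
$$
\exp(\beta_\ell s_ej_e\sigma_e)=\cosh(\beta_\ell j_e)\bigl(1+s_e\tanh(\beta_\ell j_e)\sigma_e\bigr)
$$
and sum over the internal spins of both systems. Adding $\CC$ multiplies the weight of each configuration of the other spins by $e^{c_T+O(\eta+\kappa_N)}W_1(\sigma)W_2(\tau)$, which gives both equations.
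\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThCavity}.} Fix $\eta$ and consider the following function of the hot system,
$$
U(\sigma)=U(\omega,\sigma)=\sum_{T\in\mathcal T}\frac{w_T}{\gamma_TN^{n(T)}}\sum_{\text{copies }\CC\text{ of }T}s_\CC\,\sigma_{I(\CC)}.
$$
Let $t_N=\sqrt{\kappa_N}$ and let $\mu$ be the probability measure proportional to $G_{\beta_1}(\sigma)\exp(t_NNU(\sigma))$. By Jensen's inequality and (\ref{density}),
$$
t_NN\la U\ra\leq\log\la e^{t_NNU}\ra\leq2\kappa_NN+\log G_{\beta_1}(e^{t_NNU}).
$$
By Jensen's inequality again, $\log G_{\beta_1}(e^{t_NNU})=-\log\mu(e^{-t_NNU})\leq t_NN\mu(U)$. Hence
\begin{equation}
\e\la U\ra\leq\e\mu(U)+2\sqrt{\kappa_N}.
\label{compare}
\end{equation}
Lemma \ref{LemPlant} and (\ref{cav1}) give
\begin{equation}
\e\la U\ra=\sum_Tw_T\,\e A_T(\nu)+O(\eta)+o(1).
\label{sideA}
\end{equation}

To compute $\e\mu(U)$ in the same way, we must check that planting a copy $\CC$ of some $T\in\mathcal T$ has a negligible effect on the factor $\exp(t_NNU)$. A copy of $T'\in\mathcal T$ that is created or destroyed by the planting contains a site of $\CC$. One of its components therefore lies within a bounded distance of $\CC$. The internal sites of $\CC$ are isolated in $\omega$, its terminals are asymptotically uniform, and the expected number of clauses within a given distance of a uniform site is bounded. So the number of choices for this component is tight. For each other component the number of choices is $O(N)$ in probability, because the expected number of embeddings of a given tree into $\omega$ is $O(N)$. It follows that the random variables
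$$
N\max_\sigma\bigl|U(\omega+\CC,\sigma)-U(\omega,\sigma)\bigr|
$$
are tight. Since $t_N\to0$, planting changes $\exp(t_NNU(\sigma))$ by a factor that tends to one in probability, uniformly in $\sigma$.

The function $U(\omega,\cdot)$ does not depend on the spins at isolated sites, so under $\mu$ these spins are uniform and independent of the others. Summing over the internal spins as in Lemma \ref{LemCavity} and applying Lemma \ref{LemPlant}, we get
\begin{equation}
\e\mu(U)=\sum_Tw_T\,\e B_T(\mu)+O(\eta)+o(1)\leq c+O(\eta)+o(1).
\label{sideB}
\end{equation}
The last inequality uses that the same measure $\mu$ appears for all $T$. The constants in the terms $O(\eta)$ do not depend on $\eta$. It remains to combine (\ref{compare}), (\ref{sideA}) and (\ref{sideB}), and to let $N\to\infty$ and then $\eta\downarrow0$.
\qed

\section{Consequences of the cavity equations for the overlap}\label{SecOverlap}

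In this section we prove Theorem \ref{ThRigid}. We write
$$
r_\ell=R(\sigma^1,\tau^\ell),
$$
so that $r_1\to u$ in probability by (\ref{self}), and we need to show that $r_2^2\to u^2$ in probability.

A \emph{chain} of length $L$ is a gadget made of $L$ tuples of the same size $k$, in which consecutive tuples share one vertex and other pairs of tuples are disjoint. It has $p=(k-2)L+2$ terminals. When we expand the product in (\ref{defW}), only the empty and the full product survive the average over the internal spins. Therefore
\begin{equation}
W_1(\sigma)=1+as_T\sigma_I,\qquad W_2(\tau)=1+bs_T\tau_I,
\label{chain}
\end{equation}
where
\begin{equation}
a=\prod_{e\in T}\tanh(\beta_1j_e),\qquad b=\prod_{e\in T}\tanh(\beta_2j_e).
\label{ab}
\end{equation}
We will use the following elementary expansion.

\begin{lemma}\label{LemExpand}
Let $g(x,y)$ be a smooth function of $x,y\in[-1/2,1/2]^d$, let $0<a\leq b\leq1/2$, and let $s$ be uniform on $\{-1,+1\}^d$. Then
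\begin{align*}
\e\,s_1\cdots s_d\,g(as,bs)&=b^d\bigl(\partial_{y_1}\cdots\partial_{y_d}g(0,0)+O(b+a/b)\bigr),\\
\e\,s_1\cdots s_d\,g(as,0)&=O(a^d).
\end{align*}
The constants depend only on $d$ and on a bound for the derivatives of $g$ of order at most $d+1$.
\end{lemma}
\textbf{Proof.} By the fundamental theorem of calculus, the first expectation is the average over $z\in[-1,1]^d$ of $\prod_{m\leq d}(a\partial_{x_m}+b\partial_{y_m})g$ evaluated at $(az,bz)$. Each term containing a derivative in $x$ is $O(ab^{d-1})$, and replacing $(az,bz)$ by zero in the remaining term costs $O(b^{d+1})$. The second statement follows from the same representation.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThRigid} when $\Lambda_2\neq0$.} Fix $j>0$ in the support of $\Lambda_2$. We use chains of length $L$ with $k=2$ and all $j_e=j$. Then $a=\tanh^L(\beta_1j)$ and $b=\tanh^L(\beta_2j)$, so
\begin{equation}
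b\to0\quad\text{and}\quad a/b\to0\quad\text{as }L\to\infty.
\label{scales}
\end{equation}
Consider three gadgets:
\begin{enumerate}
\item[(i)] one chain;
\item[(ii)] two disjoint chains;
\item[(iii)] the \emph{star}, in which four chains are joined at one endpoint, called the center.
\end{enumerate}
Let $d=1,2,4$ be the number of chains, and let $s_m$ be the product of the signs along the $m$th chain, so that $s_T=s_1\cdots s_d$. Let $X_m$ and $Y_m$ be the products of the spins of $\sigma$ and of $\tau$ over the terminals of the gadget that lie on the $m$th chain. There are two such terminals in (i) and (ii), and one in (iii). By the computation that gave (\ref{chain}),
$$
W_1(\sigma)=w\bigl((as_mX_m)_{m\leq d}\bigr),\qquad W_2(\tau)=w\bigl((bs_mY_m)_{m\leq d}\bigr),
$$
where $w(z)=\prod_{m\leq d}(1+z_m)$ in (i) and (ii), while for the star
\begin{equation}
w(z)=\frac12\prod_{m\leq4}(1+z_m)+\frac12\prod_{m\leq4}(1-z_m)=1+\sum_{m<m'}z_mz_{m'}+z_1z_2z_3z_4.
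\label{star}
\end{equation}
In each case $w\geq1/16$ on $[-1/2,1/2]^d$. Hence the derivatives of order at most five of
$$
g(x,y)=\frac{\la\sigma_I\,w((x_mX_m)_m)\,w((y_mY_m)_m)\ra}{\la w((x_mX_m)_m)\,w((y_mY_m)_m)\ra}
$$
are bounded by absolute constants, and the same is true with any probability measure in place of $\nu$.

By the second part of Lemma \ref{LemExpand}, $|B_T(\mu)|\leq Ca^d$ for every $\mu$. Theorem \ref{ThCavity} with $w_T=\pm1$ gives $\limsup_N|\e A_T(\nu)|\leq Ca^d$. By the first part of Lemma \ref{LemExpand},
$$
\limsup_{N\to\infty}\bigl|\e\,\partial_{y_1}\cdots\partial_{y_d}g(0,0)\bigr|\leq C(b+a/b),
$$
where $\e$ includes the average over $I$. The left hand side does not depend on $L$, so it is zero by (\ref{scales}).

It remains to compute the derivatives. In case (i) the derivative is $\la\sigma_IY_1\ra-\la\sigma_I\ra\la Y_1\ra$, and averaging over the two terminals gives
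\begin{equation}
\e\la r_1^2-r_2^2\ra\to0.
\label{id1}
\end{equation}
For two functions $Y,Y'$ of $\tau$, put
$$
Q(Y,Y')=2\la\sigma_I\ra\la Y\ra\la Y'\ra-\la\sigma_IY\ra\la Y'\ra-\la\sigma_IY'\ra\la Y\ra.
$$
In case (ii) the derivative is $\la\sigma_I\tau_I\ra-\la\sigma_I\ra\la\tau_I\ra+Q(Y_1,Y_2)$. In case (iii), by (\ref{star}), it is
$$
\la\sigma_I\tau_I\ra-\la\sigma_I\ra\la\tau_I\ra+Q(Y_1Y_2,Y_3Y_4)+Q(Y_1Y_3,Y_2Y_4)+Q(Y_1Y_4,Y_2Y_3).
$$
The average of each term $Q$ over the four terminals is $2\la r_2^2r_3^2-r_1^2r_2^2\ra$. Therefore
\begin{align}
\e\la r_1^4-r_2^4\ra+2\,\e\la r_2^2r_3^2-r_1^2r_2^2\ra&\to0,
\label{id2}\\
\e\la r_1^4-r_2^4\ra+6\,\e\la r_2^2r_3^2-r_1^2r_2^2\ra&\to0.
\label{id3}
\end{align}
These two equations imply $\e\la r_1^4-r_2^4\ra\to0$. Together with (\ref{id1}) and (\ref{self}), this gives $\e\la r_2^2\ra\to u^2$ and $\e\la r_2^4\ra\to u^4$, so $\e\la(r_2^2-u^2)^2\ra\to0$.
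\qed

\medskip
When $k\geq3$, the number of terminals of a chain grows with its length. In this case we keep the length fixed and vary the couplings.

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThRigid} when $\Lambda_2=0$.} By (B), for some $k\geq3$ the support of $\Lambda_k$ contains an open interval of positive numbers. Fix $L\geq2$ and consider chains with $j_1,\ldots,j_L$ in this interval. The Jacobian of $(\log a,\log b)$ in (\ref{ab}) with respect to $(j_1,j_2)$ is
$$
\det\Bigl(\frac{2\beta_\ell}{\sinh(2\beta_\ell j_m)}\Bigr)_{\ell,m\leq2}.
$$
Since $x\coth x$ is strictly increasing for $x>0$, so is $j\mapsto\sinh(2\beta_2j)/\sinh(2\beta_1j)$. The Jacobian is therefore nonzero when $j_1\neq j_2$, and the pairs $(a,b)$ of these chains cover an open rectangle $\mathcal R\subset(0,1)^2$.

By (\ref{chain}), $\e A_T(\nu)=f_N(a,b)$, where, for a uniform sign $s$,
$$
f_N(a,b)=\e\,s\,\frac{\la\sigma_I(1+as\sigma_I)(1+bs\tau_I)\ra}{\la(1+as\sigma_I)(1+bs\tau_I)\ra}.
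$$
If two of these chains $T,T'$ have the same value of $a$, then $B_T(\mu)=B_{T'}(\mu)$ for every $\mu$. Theorem \ref{ThCavity} with $c=0$ and weights $\pm(1,-1)$ shows that
\begin{equation}
f_N(a,b)-f_N(a,b')\to0\quad\text{for all }(a,b),(a,b')\in\mathcal R.
\label{flat}
\end{equation}

Consider the open set of $(a,b)\in\mathbb C^2$ for which all four numbers $(1\pm a)(1\pm b)$ have positive real part. It contains $(-1,1)^2$, and on it the functions $f_N$ are holomorphic and locally uniformly bounded. By Montel's theorem, every subsequence has a further subsequence that converges locally uniformly, with derivatives, to some holomorphic $f$. By (\ref{flat}), $\partial_bf=0$ on $\mathcal R$, and hence on $(-1,1)^2$. It follows that
$$
\partial_bf_N(0,0)=\e\la r_1^p-r_2^p\ra\to0,\qquad p=(k-2)L+2.
$$

The choices $L=2$ and $L=4$ give two different even exponents, $2k-2$ and $4k-6$. By (\ref{self}), any limit in distribution of $|r_2|$ has $L^p$ norm equal to $|u|$ for both of them. By the equality case of Jensen's inequality, this limit is the constant $|u|$.
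\qed

\section{Main Fourier argument}\label{SecFourier}

We now deduce Theorem \ref{ThSoft} from Theorem \ref{ThRigid}. Given the sites and the absolute values of the couplings, any function $f$ of the signs has an expansion
$$
f=\sum_{S\subseteq\omega}\hat f(S)\,s_S,\qquad s_S=\prod_{e\in S}s_e,
$$
in the orthonormal basis $(s_S)$. The \emph{degree} of a site in $S$ is the number of its appearances in the clauses of $S$, counted with multiplicity.

\medskip
\noindent
\textbf{Gauge symmetry.} Fix a site $i$. Suppose that we flip $\sigma_i$ and $\tau_i$, together with the sign of every clause in which $i$ appears an odd number of times. The exponent in (\ref{defF}) does not change, while $s_S$ changes sign exactly when $i$ has odd degree in $S$. This has two consequences:
\begin{enumerate}
\item[(G1)] $\hat F(S)=0$ unless all degrees in $S$ are even;
\item[(G2)] the coefficient of $s_S$ in $\la\tau_1\tau_2\ra$ is zero unless the sites of odd degree in $S$ are exactly $1$ and $2$.
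\end{enumerate}

\noindent
\textbf{Resampling a bounded number of signs.} Fix $M\geq1$. Let $\omega'$ be obtained from $\omega$ by resampling each sign independently with probability $M/N$, and let $\nu'$ be the coupled Gibbs measure for $\omega'$. The corresponding noise operator is
$$
Pf=\e\bigl(f(\omega')\,\big|\,\omega\bigr)=\sum_S\rho^{|S|}\hat f(S)\,s_S,\qquad\rho=1-\frac MN.
$$
The density of $\nu'$ with respect to $\nu$ is at most $\exp(4(\beta_1+\beta_2)\sum|J_e|)$, where the sum is over the resampled clauses. This sum has expectation $O(M)$, so the bound on the density is tight. Therefore Theorem \ref{ThRigid} implies that, for every fixed $M$,
\begin{equation}
\e\,(\nu\otimes\nu')\Bigl(\bigl(R(\sigma^1,\tau^2)^2-u^2\bigr)^2\Bigr)\to0,
\label{persist}
\end{equation}
where $(\sigma^1,\tau^1)$ is sampled from $\nu$ and $(\sigma^2,\tau^2)$ from $\nu'$.

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThSoft} when $\Lambda_2=0$.} Let $S$ be a set of clauses whose sites of odd degree are exactly $1$ and $2$, and let $D=\sum_{e\in S}k_e\geq3|S|$. All other sites in $V(S)$ have degree at least two, so $|V(S)|\leq D/2+1$ and
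$$
\exc(S)\geq\frac D2-|S|-1\geq\frac{|S|}2-1.
$$
In particular $\exc(S)\geq0$, since $S$ is nonempty and the excess is an integer.

Take $\theta=1/4$ in Lemma \ref{LemSparse}. On the event in that lemma, either $|S|\leq4$ or $|S|>\delta N$. The expected number of sets of at most four clauses that contain the sites $1,2$ and have excess $x\geq0$ is $O(N^{-2-x})$. Thus, by (G2), with probability $1-o(1)$ the expansion of $\la\tau_1\tau_2\ra$ is supported on sets with $|S|>\delta N$, and
$$
\e\bigl(P\la\tau_1\tau_2\ra\bigr)^2\leq e^{-2M\delta}+o(1).
$$
On the other hand, by (\ref{persist}) and the exchangeability of the sites,
$$
\e\,\la\sigma_1\sigma_2\ra\,P\la\tau_1\tau_2\ra=\e\,(\nu\otimes\nu')\bigl(R(\sigma^1,\tau^2)^2\bigr)+O(1/N)\to u^2.
$$
Hence $u^2\leq e^{-M\delta}$ for every $M$, and $u=0$.
\qed

\medskip
When there are clauses of size two, the sites $1$ and $2$ can be joined by a path, and this argument does not apply. We use the star from Section \ref{SecOverlap} to produce sites of degree four.

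\medskip
\noindent
\textbf{Proof of Theorem \ref{ThSoft} when $\Lambda_2\neq0$.} Suppose that $u\neq0$. Let $T$ be the star with chains of length $L$. Both $L$ and the tolerance $\eta$ will be chosen below, independently of $M$. For a copy $\CC$ of $T$, let $e_1,\ldots,e_4$ be the clauses at its center, let $\e_e$ denote the average in $s_e$, and define
$$
D_\CC F=\prod_{m\leq4}(1-\e_{e_m})F=\sum_{S\supseteq\{e_1,\ldots,e_4\}}\hat F(S)\,s_S,
\qquad
\Phi(\omega,\CC)=(PD_\CC F)^2.
$$
Note that
\begin{equation}
|(1-\e_e)F|\leq(\beta_1+\beta_2)|J_e|,
\label{infl}
\end{equation}
so $\Phi$ is bounded uniformly in $N$. We will bound $\e\Phi(\omega+\CC,\CC)$ for a planted copy from below and from above.

\smallskip
\emph{Lower bound.} We apply $D_\CC$ to (\ref{cav2}). The first two terms on the right hand side disappear. The third depends on the signs of $\CC$ only through the four products $s_1,\ldots,s_4$ along the chains, and $D_\CC$ selects its component along $s_\CC=s_1s_2s_3s_4$. We compute this component by Lemma \ref{LemExpand} for the function
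$$
g(x,y)=\log\bigl\la w((x_m\sigma_{i_m})_m)\,w((y_m\tau_{i_m})_m)\bigr\ra,
$$
with $w$ as in (\ref{star}) and $I=(i_1,\ldots,i_4)$ the tuple of terminals. The derivative $\partial_{y_1}\cdots\partial_{y_4}g(0,0)$ equals
$$
\Gamma_I=\la\tau_I\ra-\la\tau_{i_1}\tau_{i_2}\ra\la\tau_{i_3}\tau_{i_4}\ra-\la\tau_{i_1}\tau_{i_3}\ra\la\tau_{i_2}\tau_{i_4}\ra-\la\tau_{i_1}\tau_{i_4}\ra\la\tau_{i_2}\tau_{i_3}\ra.
$$
Therefore, for all values of the signs,
$$
\bigl|D_\CC F(\omega+\CC)-b^4s_\CC\Gamma_I\bigr|\leq Cb^4(b+a/b)+C_L(\eta+\kappa_N),
$$
where $C$ is an absolute constant. Using (\ref{scales}), we choose first $L$ and then $\eta$ so that the right hand side is at most $b^4u^4$ for large $N$.

The operator $P$ is a contraction in the supremum norm. Since $\Gamma_I$ does not depend on the $4L$ signs of $\CC$, we have $P(s_\CC\Gamma_I)=\rho^{4L}s_\CC P\Gamma_I$. Hence
$$
\e\bigl|PD_\CC F(\omega+\CC)\bigr|\geq b^4\,\e|P\Gamma_I|-b^4u^4-o(1),
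$$
where on the right we may take the sites in $I$ to be independent and uniform. Averaging over them and using (\ref{persist}), we get
$$
\e\,\la\sigma_I\ra P\Gamma_I=\e\sum_{\sigma^1,\tau^1}\nu(\sigma^1,\tau^1)\Bigl[\nu'\bigl(R(\sigma^1,\tau^2)^4\bigr)-3\Bigl(\nu'\bigl(R(\sigma^1,\tau^2)^2\bigr)\Bigr)^2\Bigr]\to-2u^4.
$$
Since $|\la\sigma_I\ra|\leq1$, it follows that $\liminf_N\e|P\Gamma_I|\geq2u^4$. We conclude that, for every $M$,
\begin{equation}
\liminf_{N\to\infty}\e\Phi(\omega+\CC,\CC)\geq b^8u^8.
\label{lower}
\end{equation}

\smallskip
\emph{Upper bound.} Let $n_4(S)$ be the number of sites of degree four in $S$. A copy of the star is determined by its center and the order of the four clauses there, so each site is the center of at most $24$ copies. If $S$ contains these four clauses, then the center has degree four in $S$. Writing $\e_s$ for the average in all the signs, Parseval's identity gives
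\begin{equation}
\e_s\sum_{\text{copies }\CC}\Phi(\omega,\CC)\leq24\sum_S\rho^{2|S|}\,n_4(S)\,\hat F(S)^2.
\label{parseval}
\end{equation}
We always have $n_4(S)\leq K|S|$. By (G1), only sets with even degrees contribute to (\ref{parseval}), and for such sets
$$
n_4(S)\leq\sum_{i\in V(S)}\Bigl(\frac{\deg_S(i)}2-1\Bigr)=\sum_{e\in S}\frac{k_e}2-|V(S)|\leq\exc(S).
$$

Take any $\theta>0$ and let $\delta$ be as in Lemma \ref{LemSparse}. The event in that lemma does not depend on the signs. On this event, we treat the sets with $|S|\leq\delta N$ and $|S|>\delta N$ separately and bound (\ref{parseval}) by
$$
24\bigl(\theta+Ke^{-2M\delta}\bigr)\sum_S|S|\,\hat F(S)^2.
$$
By (\ref{infl}),
$$
\sum_S|S|\,\hat F(S)^2=\sum_{e\in\omega}\e_s\bigl((1-\e_e)F\bigr)^2\leq(\beta_1+\beta_2)^2\sum_{e\in\omega}J_e^2,
$$
and the right hand side has expectation $O(N)$. The complementary event contributes $o(N)$, because there are at most $24N$ copies and $\Phi$ is bounded. Since the star is connected, Lemma \ref{LemPlant} now gives
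\begin{equation}
\limsup_{N\to\infty}\e\Phi(\omega+\CC,\CC)\leq\frac{C}{\gamma_T}\bigl(\theta+Ke^{-2M\delta}\bigr),
\label{upper}
\end{equation}
where $C$ depends only on the model and on $\beta_1,\beta_2$.

The numbers $b$ and $\gamma_T$ do not depend on $\theta$ or $M$. Taking $\theta$ small and then $M$ large makes (\ref{upper}) contradict (\ref{lower}). Therefore $u=0$. This completes the proof of Theorem \ref{ThSoft} and, with it, of Theorem \ref{ThMain}.
\qed

\end{document}
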